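\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}

\newcommand{\cc}{\mathbb C}
\newcommand{\zz}{\mathbb Z}
\newcommand{\pp}{\mathbb P}
\newcommand{\sss}{\mathbb S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Pic}{Pic}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
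\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Stable rationality in genus 11]{Stable rationality of the moduli spaces of curves and of pointed K3 surfaces of genus 11}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $\cM_{11}\times\pp^5$ is rational. The proof rests on a model for the general polarized K3 surface of genus eleven inside the spinor variety of $\Spin_{12}$. Combined with results in genus ten, this shows that $\cM_{11,n}$ is stably rational exactly when $0\leq n\leq 8$. The moduli space of $n$-pointed K3 surfaces of genus eleven is unirational in exactly the same range, and stably rational for $1\leq n\leq 8$.

\medskip
\noindent\textbf{Mathematics Subject Classification}: 14J28, 14H10, 14E08.
\end{abstract}

\maketitle

\section*{Introduction}

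We write $\cF_{g,n}$ for the moduli space of complex K3 surfaces $S$ with a primitive polarization $H$ of genus $g$ and $n$ ordered points. In genus eleven these spaces are closely tied to the moduli of curves. By Mori and Mukai \cite{MM,M3}, the space
$$\cP=\{(S,H,C)\mid (S,H)\in\cF_{11},\ C\in|H|\}$$
is birational to $\cM_{11}$. For $n\leq 11$ this gives a fibration $\cM_{11,n}\dashrightarrow\cF_{11,n}$ with fibers $\pp^{11-n}$.

Chang and Ran \cite{CR} proved that $\cM_{11}$ is unirational, and Farkas and Verra \cite{FV} did the same for $\cF_{11,1}$. Barros \cite{Ba} showed that $\cF_{11,n}$ and $\cM_{11,n}$ are unirational for $n\leq6$, that $\cF_{11,7}$ is uniruled, and that $\cF_{11,n}$ has non-negative Kodaira dimension for $n\geq 9$. See also \cite{BMu,Ma} for $n=9$, and \cite{HS} for an explicit parametrization of $\cF_{11}$. Stable rationality of $\cM_g$ was proved by Koll\'ar and Schreyer \cite{KS} for $g\leq 6$, and recently by R\'ios Ortiz \cite{R2} for $g\leq 10$. In genus ten he uses that a general self-associated set of points is a hyperplane section of a unique canonical curve. In genus eleven such sections have codimension six among self-associated sets \cite[Thm.~D]{R1}.

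We extend the theorem of Barros to its optimal range, and replace unirationality by stable rationality.

\begin{theorem}\label{main}
The space $\cM_{11,n}$ is stably rational for $0\leq n\leq 8$, and $\cF_{11,n}$ is stably rational for $1\leq n\leq 8$. Each of $\cM_{11,n}$ and $\cF_{11,n}$ is unirational if and only if $n\leq 8$.
\end{theorem}

The cases $n\geq1$ follow quickly by combining \cite{Ba} with \cite{R1,R2}; applications to pointed curves are also announced in \cite[Rem.~4.6]{R2}. That argument places a node at a marked point of the surface, so it is not available when $n=0$. The unpointed case is the main contribution of this paper, and we prove it in a more precise form.

\begin{theorem}\label{M11}
The variety $\cM_{11}\times\pp^5$ is rational.
\end{theorem}

We do not decide whether $\cM_{11}$ is rational. Nor do we decide whether $\cF_{11}$ is stably rational, since $\cP\to\cF_{11}$ is only a Severi--Brauer fibration.

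Theorem \ref{M11} comes from a structure theorem in the spirit of Mukai's spinor model in genus seven \cite{M2}. Let $L=\cc^6$ and consider the rational quotient
$$\cX=\left\{(A,[\theta])\ \middle|\ A\in\Gr(4,\wedge^2L),\ [\theta]\in\pp(\Sym^2L^\vee\oplus\wedge^2A)\right\}\big/\mathrm{SL}(L).$$
To a general pair $(A,[\theta])$ we attach a $\pp^{12}$ which meets the spinor variety $\sss\subset\pp^{31}$ of $\Spin_{12}$ in two points and a K3 surface $S$ of genus eleven. The line through the two points meets the span $\pp^{11}$ of $S$ in a point $p$. Let $\cY$ be the space of triples $(S,H,p)$ with $p\in|H|^\vee$.

\begin{theorem}\label{model}
This construction identifies $\cX$ birationally with a bundle $\cQ\to\cY$ of smooth five-dimensional quadrics. In particular, it produces the general K3 surface of genus eleven.
\end{theorem}

Writing $\sim$ for birational equivalence, the proof of Theorem \ref{M11} is the chain
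$$\pp^{35}\ \sim\ \cX\ \sim\ \cQ\ \sim\ \cY\times\pp^5\ \sim\ \cP\times\pp^5\ \sim\ \cM_{11}\times\pp^5.$$
In \S1 we recall some facts on spinors. In \S2 we construct the surfaces and deduce the rationality of $\cX$ from a theorem of Han \cite{Ha}. In \S3 we show that the surfaces are general, and in \S4 we prove Theorem \ref{model}. In \S5 we find a rational section of $\cQ\to\cY$, using pencils of degree eight and Springer's theorem. The last section completes the proofs.

\section{Spinors and K3 surfaces of genus eleven}

Projective spaces parametrize lines. Put $J=\wedge^2L$. We view $\alpha\in J$ and $\phi\in J^\vee$ as skew matrices, paired by $\la\phi,\alpha\ra=-\frac12\tr(\phi\alpha)$. An element $g\in\mathfrak{sl}(L)$ acts by $g\cdot\alpha=g\alpha+\alpha g^t$, and dually on $J^\vee$. Let $\phi^\#\in J$ be the gradient of the Pfaffian, and put $\phi\times\chi=(\phi+\chi)^\#-\phi^\#-\chi^\#$. We use the same notation on $J$. The trilinear form $\la\phi,\chi\times\psi\ra$ is symmetric, and
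\begin{equation}\label{jordan}
\phi^\#\phi=-\Pf(\phi)1,\qquad \phi^{\#\#}=\Pf(\phi)\phi,\qquad \alpha\chi\alpha=\alpha^\#\times\chi-\la\chi,\alpha\ra\alpha .
\end{equation}
The last identity follows by differentiating the first. The entries of $\phi^\#$ are the Pl\"ucker quadrics of $\Gr(2,L^\vee)$.

Give $W=L\oplus L^\vee$ its hyperbolic quadratic form, and let $\sss$ be the family of Lagrangian subspaces that contains $L$. It has dimension $15$ and lies in $\pp(\Delta)$, where
$$\Delta=\cc\oplus J^\vee\oplus J\oplus\cc\ \ni\ (s,\phi,\alpha,s')$$
is a half-spin representation. Its equations are
\begin{equation}\label{spin}
\phi^\#=s\alpha,\qquad \alpha^\#=s'\phi,\qquad \alpha\phi=-ss'1 .
\end{equation}
Their solutions are called pure spinors. The graph of $\phi\colon L\to L^\vee$ corresponds to $z(\phi)=(1,\phi,\phi^\#,\Pf\phi)$. The subspaces $L$ and $L^\vee$ correspond to $e=(1,0,0,0)$ and $e'=(0,0,0,1)$. The group $\Spin(W)$ preserves a symplectic form and a quartic form:
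\begin{align*}
\omega(z_1,z_2)&=s_1s_2'-\la\phi_1,\alpha_2\ra+\la\phi_2,\alpha_1\ra-s_1's_2,\\
\Phi(z)&=(ss'-\la\phi,\alpha\ra)^2+4s\Pf\alpha+4s'\Pf\phi-4\la\alpha^\#,\phi^\#\ra .
\end{align*}
We need the following classical facts; see \cite{Ig,LM}.
\begin{itemize}
\item[(S1)] We have $\omega(z(\phi),z(\chi))=\Pf(\chi-\phi)$. Two points of $\sss$ are transverse Lagrangians if and only if $\omega$ does not vanish on them. The group $\Spin(W)$ is transitive on such pairs, and the stabilizer of $([e],[e'])$ in $\mathrm{SO}(W)$ is $\mathrm{GL}(L)$.
\item[(S2)] If $\Phi(z)\neq0$, then $z=z_1+z_2$ for a unique unordered pair of pure spinors, and $\Phi(z)=\omega(z_1,z_2)^2$.
\item[(S3)] For pure spinors $z_1,z_2,z_3$ and $\omega_{ij}=\omega(z_i,z_j)$,
$$\Phi(z_1+z_2+z_3)=\omega_{12}^2+\omega_{23}^2+\omega_{31}^2-2(\omega_{12}\omega_{23}+\omega_{23}\omega_{31}+\omega_{31}\omega_{12}).$$
\end{itemize}
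By (S1), it is enough to check (S3) on multiples of $e$, $e'$ and $z(\phi)$.

Let $(S,H)$ be a K3 surface of genus eleven, embedded in $\pp(V^\vee)$, where $V=H^0(H)$. Let $\cK_S\subset\wedge^2V$ be the kernel of the Gaussian map $\wedge^2V\to H^0(\Omega^1_S(2H))$. Its elements are the skew forms on $V^\vee$ that vanish on the tangent lines of $S$.

\begin{lemma}\label{wahl}
No non-zero element of $\cK_S$ vanishes on a hyperplane of $V^\vee$. For general $S$ we have $\dim\cK_S\leq 6$.
\end{lemma}

\begin{proof}
A form vanishing on a hyperplane is decomposable, and $s_1\wedge s_2\in\cK_S$ forces $s_1/s_2$ to be constant. So $\cK_S$ injects into the kernel of the Wahl map $\wedge^2H^0(K_C)\to H^0(3K_C)$ of a hyperplane section $C$. In general this map has corank one \cite{CLM}, and its kernel has dimension $55-49=6$.
\end{proof}

\begin{definition}
A \emph{spinor map} is a linear map $j\colon V^\vee\to\Delta$ that induces a morphism $S\to\sss$. Two spinor maps are \emph{equivalent} if they differ by $\cc^*\times\Spin(W)$. We put $\omega_j=j^*\omega$ and $\Phi_j=j^*\Phi$.
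\end{definition}

By (S1), the section $\omega_j(x,\cdot)\in V$ vanishes to order at least three at $x\in S$. In particular $\omega_j\in\cK_S$. The tautological sequence of $\sss$ pulls back to
\begin{equation}\label{taut}
0\to G^\vee\to W\otimes\cO_S\to G\to0 .
\end{equation}
The Mukai vector $v=(\mathrm{rk},c_1,\chi-\mathrm{rk})$ of $G$ is $(6,2H,6)$, and $T_\sss$ pulls back to $\wedge^2G$.

\section{A Pfaffian construction of K3 surfaces}

Let $A\subset J$ be a general subspace of dimension $d\in\{3,4\}$. The case $d=3$ is needed only in Proposition \ref{smooth}. Put $P=A^\perp\subset J^\vee$ and $X=\Gr(2,L^\vee)\cap\pp(P)$. Given $\theta=(r,\xi)$ with $r\in\Sym^2L^\vee$ and $\xi=\sum a_i\wedge a_i'\in\wedge^2A$, define
$$\Theta\colon J\to\mathfrak{sl}(L),\qquad \Theta(\alpha)=\alpha r+\sum\big(a_i(a_i'\times\alpha)-a_i'(a_i\times\alpha)\big).$$
For $\phi\in J^\vee$ put $\Omega_\phi(\alpha,\beta)=\la\phi,\Theta(\alpha)\cdot\beta\ra=-\tr(\Theta(\alpha)\beta\phi)$. Polarizing the last identity in \eqref{jordan} gives
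\begin{equation}\label{bracket}
\begin{aligned}
\Theta(\alpha)\cdot\beta=\alpha r\beta-\beta r\alpha&+\sum\big((a_i\times\beta)\times(a_i'\times\alpha)-(a_i'\times\beta)\times(a_i\times\alpha)\big)\\
&+\sum\big(\la\alpha\times\beta,a_i\ra a_i'-\la\alpha\times\beta,a_i'\ra a_i\big).
\end{aligned}
\end{equation}
The first line is skew in $\alpha,\beta$, and the second lies in $A$. Hence \emph{$\Omega_\phi$ is skew for $\phi\in P$}. Since $\Theta(\alpha)$ is traceless, for all $\phi,b\in J^\vee$ we also have
\begin{equation}\label{shift}
\Omega_\phi(\alpha,\phi^\#)=0,\qquad \Omega_\phi(\alpha,b\times\phi)=-\Omega_b(\alpha,\phi^\#).
\end{equation}

\begin{definition}
An injective linear map $T\colon P\to J$ is \emph{adapted} to $(A,\theta)$ if there is a skew form $\eta$ on $J$ such that
$$\Omega_\phi(\alpha,T\phi)=\eta(\alpha,\phi^\#)\quad\text{and}\quad\eta(\alpha,T\phi)=0\qquad\text{for all }\alpha\in J,\ \phi\in P.$$
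\end{definition}

Let $\theta_0=(1,0)$, and identify $J=J^\vee=\mathfrak{so}_6$. At $\theta_0$ we have $\Omega_\phi(\alpha,\beta)=\la\phi,[\alpha,\beta]\ra$, so the inclusion $\iota\colon P\to J$ is adapted, with $\eta=0$. By \emph{near $\theta_0$} we mean that $(A,\theta)$ lies in a small Euclidean neighborhood of $(A_0,\theta_0)$, with $A_0$ general.

We will use that \emph{the $36$ quadrics given by the entries of $\phi^2$ and $\phi^\#$ are linearly independent on $P$}. They are independent on $J^\vee$, where they span three non-isomorphic irreducible $\mathrm{SO}_6$-modules. They vanish on the fivefold of isotropic planes. This fivefold and its general linear sections of positive dimension are irreducible and non-degenerate, so they lie on no reducible quadric. Independence therefore survives restriction to $d$ general hyperplanes.

\begin{proposition}\label{exist}
Near $\theta_0$ there is an adapted map $T$, holomorphic in $(A,\theta)$ and equal to $\iota$ for $\theta=\theta_0$. Up to scalars, it is the only adapted map close to $\iota$. The linear maps $T'\colon P\to J$ satisfying
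\begin{equation}\label{kernel}
\Omega_\phi(\,\cdot\,,T'\phi)=0\quad\text{for all }[\phi]\in X
\end{equation}
are exactly the maps $\phi\mapsto\lambda T\phi+b\times\phi$, with $\lambda\in\cc$ and $b\in J^\vee$.
\end{proposition}

\begin{proof}
Let $\widehat T\subset J^\vee\otimes\cO_X$ be the bundle of affine tangent spaces to the Grassmannian. It has rank $9$ and determinant $\cO(-3)$. As $\Theta(\alpha)\cdot\phi\in\widehat T_\phi$, the forms $\Omega_\phi$ give a section of $\wedge^2\widehat T\otimes\cO(1)$. Its fourth exterior power is a section of $\wedge^8\widehat T\otimes\cO(4)=\widehat T^\vee(1)$, which spans the kernel wherever the rank is $8$. With $\mathsf Q$ the universal quotient bundle, we have
$$0\to\wedge^2\mathsf Q|_X\to J\otimes\cO_X(1)\to\widehat T^\vee(1)\to0 .$$
By Bott's theorem, $\wedge^2\mathsf Q\otimes\cO(-i)$ is acyclic on the Grassmannian for $1\leq i\leq4$. The Koszul complex then shows that $H^1(X,\wedge^2\mathsf Q)=0$, and that $H^0(X,\wedge^2\mathsf Q)$ consists of the maps $\phi\mapsto b\times\phi$. So our section lifts to a linear map $T$ satisfying \eqref{kernel}, holomorphically in the parameters.

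At $\theta_0$ the general rank is $8$, because a general $[\phi]\in X$ has centralizer $\mathfrak{so}_2\oplus\mathfrak{so}_4$. The section of the kernel given by $\iota$ vanishes only at isotropic planes, hence in codimension three. After rescaling we may therefore take $T=\iota$ at $\theta_0$. The zero locus still has codimension at least two nearby, and this gives the description of all solutions of \eqref{kernel}.

The Grassmannian is arithmetically Cohen--Macaulay, so $X$ has the same syzygies. Its ideal is generated by the $15$ entries of $\phi^\#$, and their linear syzygies are the $35$ relations $\la g\cdot\phi,\phi^\#\ra=0$ with $g\in\mathfrak{sl}(L)$; see \cite[\S6.4]{We}. Thus $\Omega_\phi(\alpha,T\phi)=\eta(\alpha,\phi^\#)$ on $P$ for a unique bilinear form $\eta$. Skewness of $\Omega_\phi$ gives $\eta(T\phi,\phi^\#)=0$. Hence, for a unique $g\in\mathfrak{sl}(L)$,
$$\eta(T\phi,\beta)=\la g\cdot\phi,\beta\ra .$$
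By \eqref{shift}, adding $b\times\phi$ to $T\phi$ replaces $\eta$ by $\eta-\Omega_b$. At $\theta_0$ this gives $g=-b+O(|b|^2)$. By the implicit function theorem, there is a unique small $b$ for which the matrix $g$ is symmetric. We make this choice. An adapted map has $g=0$, so the uniqueness claim follows once we show that $T$ is adapted.

By \eqref{shift}, $\eta(\phi^\#,\phi^\#)=-\Omega_\phi(T\phi,\phi^\#)=0$ for $\phi\in P$. The points $[\phi^\#]$ are dense in the intersection of the $d$ quadrics $\la\alpha^\#,a\ra=0$, $a\in A$. Indeed, they fill a subvariety of dimension $14-d$, and the intersection is integral of that dimension by Bertini's theorem, since the base locus of the Pl\"ucker quadrics has codimension six. It follows that $\eta(\alpha,\alpha)=\la\alpha^\#,a\ra$ for some $a\in A$. Taking $\alpha=T\phi$, we get
$$\la g\cdot\phi,T\phi\ra=\la(T\phi)^\#,a\ra\qquad\text{for all }\phi\in P .$$
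For $T=\iota$ this reads $\tr(g\phi^2)=\la\phi^\#,a\ra$. With $g$ symmetric, independence of the $36$ quadrics forces $g=0$ and $a=0$. The same conclusion holds for $T$ close to $\iota$. So $\eta$ is skew and $T$ is adapted.
\end{proof}

To $T$ we attach the linear space
$$M=\{(s,\phi,T\phi,s')\mid \phi\in P,\ s,s'\in\cc\}\subset\Delta .$$
For $T=\iota$, the equations \eqref{spin} give $(s-s')\phi=0$ on $\sss\cap\pp(M)$. This scheme thus consists of the reduced points $[e]$, $[e']$ and a linear section $Y_0$ of
$$\Sigma=\{[s,\phi,\phi,s]\mid \phi^\#=s\phi,\ \phi^2=-s^2\}.$$
Under $\mathfrak{so}_6\cong\mathfrak{sl}_4$ and $\cc\oplus\mathfrak{sl}_4\cong\mathfrak{gl}_4$, the scheme $\Sigma$ is the Segre variety $\pp^3\times\pp^3$ of rank one matrices $xy^t$. For a suitable orthogonal splitting $W=\wedge^2\cc^4\oplus\wedge^2\cc^4$, the point $xy^t$ is the Lagrangian $(x\wedge\cc^4)\oplus(y\wedge\cc^4)$. In these terms
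\begin{equation}\label{segre}
Y_0=\{[xy^t]\mid y^tax=0\text{ for all }a\in A\}.
\end{equation}
A general subspace of $\mathfrak{gl}_4$ of dimension $d$ is moved into $\mathfrak{sl}_4$ by multiplication with an invertible matrix. So $Y_0$ is a general linear section of $\pp^3\times\pp^3$ of codimension $d$.

\begin{proposition}\label{flat}
Near $\theta_0$, the scheme $\sss\cap\pp(M)$ is the disjoint union of $[e]$, $[e']$ and a smooth deformation $Y$ of $Y_0$.
\end{proposition}

\begin{proof}
For $\beta\in J$, the quadric
$$F_\beta(s,\phi,\alpha,s')=\Omega_\phi(\beta,\alpha)-\eta(\beta,\phi^\#-s\alpha)$$
vanishes on $\sss$ by \eqref{spin}, and on $M$ because $T$ is adapted. Write $F_\beta=\sum m_{\beta i}\ell_i$, where $\ell_1,\dots,\ell_{15+d}$ are the equations of $M$. On $\sss$ we get relations $\sum m_{\beta i}\ell_i=0$.

At $\theta_0$ and at a point $[s,\phi,\phi,s]\in Y_0$, the differential $dF_\beta=\sum m_{\beta i}d\ell_i$ vanishes only if $[\beta,\phi]=0$. Non-zero adjoint orbits of $\mathfrak{sl}_4$ have dimension at least six, so $(m_{\beta i})$ has rank at least six there. Near this point, and for all nearby parameters, six of the $\ell_i$ can therefore be eliminated. The remaining $9+d$ equations define the smooth variety $Y_0$, of codimension $9+d$ in $\sss$, so their differentials are independent. Hence the family is smooth along $Y_0$. The reduced points $[e]$, $[e']$ persist, and by properness nothing else appears.
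\end{proof}

From now on $d=4$, and we write $S$, $S_0$ for $Y$, $Y_0$. These are K3 surfaces of degree $20$. The span of $S$ is a hyperplane $\pp(V^\vee)\subset\pp(M)$ close to $\{s=s'\}$. It meets the line through $[e]$ and $[e']$ in a third point $p$, and the inclusion $j\colon V^\vee\to\Delta$ is a spinor map.

\begin{lemma}\label{unique}
Near $\theta_0$, if $\xi$ is non-degenerate, then every adapted map is a multiple of $T$.
\end{lemma}

\begin{proof}
An adapted map has the form $T'\phi=\lambda T\phi+b\times\phi$, with $\eta'=\lambda\eta-\Omega_b$. Since $\Omega_b$ is skew and $\xi$ is non-degenerate, \eqref{bracket} gives $b\in P$. Polarization gives $\eta(\alpha,b\times\phi)=\Omega_\phi(\alpha,Tb)+\Omega_b(\alpha,T\phi)$. Together with \eqref{shift} this yields
$$0=\eta'(\alpha,T'\phi)=\Omega_\phi(\alpha,\lambda Tb+b^\#)\qquad\text{for all }\alpha\in J,\ \phi\in P.$$
No non-zero element of $\mathfrak{so}_6$ commutes with all of $P$. So near $\theta_0$ we conclude that $\lambda Tb+b^\#=0$.

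Suppose $b\neq0$. If $\lambda=0$, then $T'b=0$. Otherwise take $\lambda=1$. Then $[z(-b)]$ lies on $S$, whose equation in the chart $s=1$ is $\phi^\#=T\phi$. Its tangent vectors at that point lie in $\ker T'$. Both cases contradict injectivity.
\end{proof}

Being adapted is a constructible condition. By the lemma, $(A,[\theta])\mapsto[T]$ is therefore an equivariant rational map. Rescaling $T$ amounts to the action of the center of $\mathrm{GL}(L)$ on $\pp(\Delta)$. Thus the data $(S,H,p)$ and the class of $(j,[e],[e'])$ depend rationally on the point of $\cX$.

\begin{proposition}\label{rational}
The variety $\cX$ is rational of dimension $35$.
\end{proposition}

\begin{proof}
We first check that $\mathrm{PGL}(L)$ acts generically freely on $\Gr(4,J)$. The Pfaffian cubic surface in $\pp(A)$ is general \cite{Be1}, so it has no automorphisms. An element fixing $A$ thus acts on it by a scalar, and commutes with the operators $a_ia_1^{-1}$, where $a_1,\dots,a_4$ is a basis. The operator $a_2a_1^{-1}$ has three eigenspaces of dimension two. The blocks of the other two operators above the diagonal are general $2\times2$ matrices. So only scalars commute with all of them.

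Let $\mathcal G$ be the nine-dimensional quotient. The center of $\mathrm{SL}(L)$ acts trivially on the bundles $(\Sym^2L^\vee\oplus\wedge^2A)\otimes\det A$ and $A^{\oplus4}\otimes\det A^\vee$. They descend to an open subset of $\mathcal G$, whence
$$\cX\sim\mathcal G\times\pp^{26},\qquad (\cc^4\otimes J)/\mathrm{GL}(L)\sim\mathcal G\times\pp^{15}.$$
The second quotient is rational by \cite[Thm.~1.3]{Ha}.
\end{proof}

\section{Degeneration to determinantal surfaces}

We now study the construction to first order at $\theta_0$. The coordinates $(s,\phi)$ identify the spaces $V^\vee$ of nearby surfaces with $V_0^\vee=A^\perp\subset\mathfrak{gl}_4$. The form $\omega_j$ vanishes at $\theta_0$. For $\theta=(1,\xi)$ we write $\omega_j=\dot\omega(\xi)+O(|\xi|^2)$. By continuity, $\dot\omega(\xi)\in\cK_{S_0}$.

\begin{lemma}\label{first}
Up to a non-zero constant, and with products taken in $\mathfrak{gl}_4$,
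$$\dot\omega(a\wedge a')(\phi,\chi)=\tr\big(\chi(a\phi a'-a'\phi a)\big).$$
For general $[\phi]\in S_0$, the map $\wedge^2A\to V_0$, $\xi\mapsto\dot\omega(\xi)(\phi,\cdot)$, is injective.
\end{lemma}

\begin{proof}
Differentiating \eqref{kernel} in the direction $a\wedge a'$ gives, for $[\phi]\in X$,
$$[\phi,\dot T\phi]=a'\times(\phi\times(a\times\phi))-a\times(\phi\times(a'\times\phi)).$$
In $\mathfrak{sl}_4$ the pairing is a multiple of the trace form, and $u\times u'$ is the traceless part of $\kappa(uu'+u'u)$ for a constant $\kappa\neq0$. On $X$ the $4\times4$ matrix $\phi^2$ is therefore a scalar $\mu$, and $\phi\times(a\times\phi)=2\kappa^2(\mu a+\phi a\phi)$. So the right side equals $2\kappa^3[\phi,a\phi a'-a'\phi a]$. By Proposition \ref{exist}, $\dot T\phi$ is the traceless part of $2\kappa^3(a\phi a'-a'\phi a)$, up to the symmetric maps $\lambda\phi+b\times\phi$.

On the hyperplane $P=\{s=0\}$ we have $\omega_j(\phi,\chi)=\la\chi,T\phi\ra-\la\phi,T\chi\ra$, which proves the formula there. For $\phi=xy^t$ and $\chi=x'y'^t$ we have $\tr(\chi a\phi a')=(y'^tax)(y^ta'x')$. This vanishes doubly on the diagonal of $S_0\times S_0$. So both sides of the formula lie in $\cK_{S_0}$, and they agree by Lemma \ref{wahl}.

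Suppose that $\dot\omega(\xi)(xy^t,\cdot)=0$. Then $m=\sum\big((a_ix)(y^ta_i')-(a_i'x)(y^ta_i)\big)$ lies in $A$. It satisfies $mx=0$ and $y^tm=0$, so $m=0$ because the intersection \eqref{segre} is transverse. The maps $a\mapsto ax$ and $a\mapsto y^ta$ on $A$ have one-dimensional kernels $A_1$ and $A_2$, which are distinct for the same reason. Hence $\wedge^2A\to(A/A_1)\otimes(A/A_2)$ is injective, and $\xi=0$.
\end{proof}

\begin{lemma}\label{inj}
A general point of $\cX$ is determined by the $\Spin(W)$-orbit of $(S\subset\sss,[e],[e'])$.
\end{lemma}

\begin{proof}
The surface and the two points span $\pp(M)$. So they determine $(A,[T])$ up to $\mathrm{SL}(L)$. It remains to see that, for fixed $T$, condition \eqref{kernel} has only one solution $\theta'=(r',\xi')$ up to scalars. The condition is linear in $\theta'$, so it suffices to check this for $T=\iota$.

In that case it says that $\dot T=0$ solves the linearization of \eqref{kernel} at $\theta_0$ in the direction $\theta'$. For $\theta=(r,0)$, the symmetric map $\phi\mapsto r^{-1}\phi r^{-1}$ solves \eqref{kernel}. So every solution $\dot T$ of the linearization has antisymmetrization $\dot\omega(\xi')|_P$, and $\xi'=0$ by Lemmas \ref{wahl} and \ref{first}. In terms of $6\times 6$ matrices, we are left with $\tr(\alpha r'\phi^2)=0$ on $X$. By independence of the $36$ quadrics, $\alpha r'$ is skew for every skew $\alpha$. Hence $r'$ is a scalar.
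\end{proof}

\begin{proposition}\label{dom}
At a general point of $\cX$ we have $H^0(G)=W$ and $\End G=\cc$. The map $\cX\dashrightarrow\cF_{11}$ is dominant.
\end{proposition}

\begin{proof}
Each projection embeds $S_0$ as a quartic in $\pp^3$. The bundle $G$ on $S_0$ is the sum of the two pullbacks of $\Omega^1_{\pp^3}(2)$, so $H^0(G)=W$. This is equivalent to $H^0(G^\vee)=H^1(G^\vee)=0$, which is an open condition. When it holds, $\End G$ is the algebra of operators on $W$ preserving all fibers of $G^\vee$. Equivalently, it is the space of bilinear forms that vanish on all these fibers.

On $S_0$ this space has dimension two. A form on one summand $\wedge^2\cc^4$ that vanishes on $x\wedge\cc^4$ for all $x$ in a quartic does so for all $x$, since the condition is quadratic in $x$. It is then a multiple of the Pl\"ucker form. A form pairing the two summands is a combination of $2\times2$ minors, hence a quadric containing $\Sigma$. If it vanishes on the fibers, this quadric is singular along the span of $S_0$. Since $\Sigma$ projects dominantly to $\pp^3$ from that span, the quadric is zero.

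Suppose that the general $G$ is not simple. Then $\End G$ has constant dimension near $\theta_0$, and the two self-adjoint idempotents deform. So $W$ splits orthogonally into two six-dimensional spaces, compatibly with $G^\vee$. In dimension six, two Lagrangians of the same family always meet. By (S1) this forces $\omega_j=0$, contradicting Lemma \ref{first}.

Tensoring \eqref{taut} with $G^\vee$ now gives $H^1(G^\vee\otimes G^\vee)=\End G=\cc$. By Serre duality and Riemann--Roch,
$$h^0(\wedge^2G)\leq\chi(\wedge^2G)+1=71 .$$
The stabilizer of $S\to\sss$ in the $66$-dimensional group $\mathrm{SO}(W)$ is finite. So for fixed $S$, the classes of these spinor maps depend on at most five parameters. By (S2), the point $p\in\pp^{11}$ determines $\{[e],[e']\}$. By Lemma \ref{inj}, the general fiber of $\cX\dashrightarrow\cF_{11}$ has dimension at most $16$. The image therefore has dimension $19$.
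\end{proof}

Let $B$ be the base of the polarized Kuranishi family of $S_0$. Let $B_0=\{t=0\}$ be the smooth divisor over which $\cO(1,0)$ extends. The surfaces over $B_0$ embed in $\pp^3\times\pp^3$ and lie on $16-12=4$ hyperplanes, so they are again of the form \eqref{segre}. We may thus assume that $S_0$ is a general point of $B_0$. The spaces $\cK_S$ for general $S$ then extend, by saturation, to a subbundle $\cK\subset\wedge^2V$ over $B$.

\begin{corollary}\label{K}
The bundle $\cK$ has rank six, and its fiber at $S_0$ is $\dot\omega(\wedge^2A)$. For general $(S,x)$, the map $\cK_S\to V$, $w\mapsto w(x,\cdot)$, is injective. The pairs $(S,[\omega_j])$ coming from $\cX$ are dense in the space of pairs $(S,[w])$ with $w\in\cK_S$ and $S$ general.
\end{corollary}

\begin{proof}
By dominance and continuity, $\omega_j$ lies in $\cK$ near $\theta_0$. So the fiber at $S_0$ contains $\dot\omega(\wedge^2A)$, and the first two claims follow from Lemmas \ref{wahl} and \ref{first}. The closure of the image of $\cX$ in $\pp(\cK)$ is irreducible and dominates $\cF_{11}$. It contains the divisor $\pp(\cK)|_{B_0}$, so it is everything.
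\end{proof}

\section{The quadric bundle}

We first show that the form $\omega_j$ remembers $j$. We use the following theorem of Mukai \cite{M1}: a curve of genus eight without a $g^2_7$ carries a unique stable bundle of rank two with canonical determinant and six sections.

\begin{proposition}\label{recover}
On a dense open subset of $\cX$, the pair $(S,[\omega_j])$ determines $j$ up to equivalence.
\end{proposition}

\begin{proof}
Take a general point $x\in S$, and let $D\in|H|$ be the curve $\omega_j(x,\cdot)=0$. It has multiplicity at least three at $x$. By Corollary \ref{K}, the triples $(S,x,D)$ obtained in this way depend on $19+2+5=26$ parameters.

For general $S$, every member of $|H|$ is integral, and $H^0(\Omega^1_S(H))=0$ by \cite[\S5.2]{Be2}. Since $\chi(T_S(-H))=0$, the sheaf $T_S(-H)$ is acyclic. Deformations of $(S,D)$ and of $D$ are governed by the complexes $T_S\to\cO_D(D)$ and $T_S|_D\to\cO_D(D)$, which differ by this sheaf. So the forgetful map between the two smooth $30$-dimensional deformation spaces is an isomorphism. The deformation space of $D$ is smooth over the product of those of its singularities. Hence the curves with a marked point of multiplicity at least three form a family of pure dimension $30+2-6=26$. Its general member has an ordinary triple point as its only singularity, and its normalization is a general curve of genus eight. Our curve $D$ therefore has these properties. Let $\nu\colon\widetilde D\to D$ be the normalization, with $\nu^{-1}(x)=\{x_1,x_2,x_3\}$.

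Let $\Lambda\subset W$ be the fiber of $G^\vee$ at $x$, and define $\cE$ by
$$0\to G^\vee\to(W/\Lambda)\otimes\cO_S\to\cE\to0 .$$
Locally the first map is a skew $6\times6$ matrix whose Pfaffian defines $D$, and it vanishes at $x$. So $\cE$ is a torsion-free sheaf of rank two on $D$, with six-dimensional fiber at $x$. Moreover $H^0(\cE)=W/\Lambda$ and $\chi(\cE)=0$. For general $f\in\mathfrak m_x$, the length of $\cE_x/f\cE_x$ is $2\cdot3=6$, so $\mathfrak m_x\cE_x=f\cE_x$. Thus $\cE$ is a module over the blow-up of $D$ at $x$. In other words $\cE=\nu_*E$, with $E$ a bundle of rank two and degree $14$.

Choose spinor coordinates with $j(x)=[e']$. Then $D=\{s=0\}$, and away from $x$ the Pl\"ucker coordinates of the quotient $\cE$ are the entries of $\phi$. These lie in $\mathfrak m_x^2$, because $s'\phi=\alpha^\#$. Therefore $\det E\subset\nu^*H(-2\sum x_i)=K_{\widetilde D}$, and equality holds by degree. The map $H^0(E)\to\bigoplus E|_{x_i}$ is onto, so every quotient line bundle of $E$ has at least three sections. As $\widetilde D$ has no $g^2_7$, such a quotient has degree at least eight. So $E$ is stable, and it is Mukai's bundle.

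It follows that $G^\vee=\ker(H^0(E)\otimes\cO_S\to\nu_*E)$ is determined by $(S,[\omega_j])$. By Proposition \ref{dom}, the bundle $G$ determines $W=H^0(G)$ and its quadratic form up to a scalar. This determines $j$ up to equivalence.
\end{proof}

\begin{proposition}\label{q}
For general $S$ there is a quadratic map $q\colon\cK_S\to\Sym^4V$ such that $\Phi_j=q(\omega_j)$ for every spinor map $j$. It depends algebraically on $(S,H)$, and is defined over any field over which $S$ and the line bundle $H$ are defined.
\end{proposition}

\begin{proof}
We claim that no non-zero quartic vanishes on all trisecant planes of $S$. We may assume $\Pic S=\zz H$. The polarization of such a quartic is a symmetric section of $H^{\boxtimes4}$ that vanishes on the diagonals. So $H-2\delta$ is effective on $S^{[4]}$, where $2\delta$ is the exceptional divisor. The equation $3a^2-10b^2=1$ has no solution modulo five, and the least positive solution of $a^2-30b^2=1$ is $(11,2)$. By \cite[Prop.~13.1]{BM}, the closed movable cone is spanned by $H$ and $11H-20\delta$. The Beauville--Bogomolov product of the latter class with $H-2\delta$ is $220-240<0$, which is impossible for an effective class.

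Thus $F\mapsto F(x_1+x_2+x_3)$ embeds $\Sym^4V$ in the functions on $\widehat S^3$, where $\widehat S$ is the affine cone over $S$. The right side of (S3) attaches to each $w\in\cK_S$ such a function, quadratically in $w$. By Corollary \ref{K} this function lies in $\Sym^4V$ for a dense set of $w$, hence for all $w$. We call it $q(w)$. By (S3), $\Phi_j=q(\omega_j)$ for every $j$.
\end{proof}

\begin{proposition}\label{smooth}
For general $(S,p)$, the quadratic form $q_p(w)=q(w)(p)$ on $\cK_S$ is non-degenerate.
\end{proposition}

\begin{proof}
The map $q$ is meromorphic on $B$. As $S_0$ is general in $B_0$, there is an integer $m$ such that $\bar q=t^mq$ is holomorphic and non-zero at $S_0$. Near $\theta_0$ we have $\bar q(\omega_j)=t^m\Phi_j$. At $\theta_0$ we have $\omega_j=0$ and $\Phi_j(p)\neq0$. Hence $m>0$.

A general decomposable $\xi\in\wedge^2A$ lies in $\wedge^2A'$ for a general hyperplane $A'\subset A$. Put $\theta=(1,\epsilon\xi)$ with $\epsilon$ small. The adapted map of $(A',\theta)$ restricts to that of $(A,\theta)$, by the uniqueness in Proposition \ref{exist}. By Proposition \ref{flat} with $d=3$, the surface of $(A,\theta)$ lies in a small deformation of a Fano threefold in $\pp^3\times\pp^3$. The bundle $\cO(1,0)$ extends to this deformation, so $t=0$ and $\bar q(\omega_j)=0$. Dividing by $\epsilon^2$ and letting $\epsilon\to0$, we get $\bar q(\dot\omega(\xi))=0$ at $S_0$.

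A quadratic form on $\wedge^2A$ that vanishes on decomposable elements is a multiple of the Pfaffian. So at $S_0$ we have $\bar q(\dot\omega(\xi))=\Pf(\xi)F$ for all $\xi$, with $F$ a non-zero quartic. This is non-degenerate at each $p$ with $F(p)\neq0$, and non-degeneracy is an open condition.
\end{proof}

Over an open subset of $\cY$ we now define the smooth quadric bundle
$$\cQ=\left\{(S,H,p,[w:\tau])\ \middle|\ w\in\cK_S,\ \tau\in\cO(2)_p,\ \tau^2=q_p(w)\right\}.$$
It is irreducible of dimension $19+11+5=35$.

\begin{proof}[Proof of Theorem \ref{model}]
At a general point of $\cX$, write $j(p)=z+z'$ with $z\in\cc e$ and $z'\in\cc e'$. Put $\tau=\omega(z,z')$. By (S2), $(S,H,p,[\omega_j:\tau])$ is a point of $\cQ$. This point determines $j$ by Proposition \ref{recover}. Then $p$ determines the pair $\{[e],[e']\}$, and $\tau$ determines its order. By Lemma \ref{inj}, the map $\cX\dashrightarrow\cQ$ is generically injective. Both spaces have dimension $35$, so it is birational.
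\end{proof}

\section{Pencils of degree eight and a rational section}

The goal of this section is the following statement.

\begin{proposition}\label{section}
The generic fiber of $\cQ\to\cY$ has a rational point.
\end{proposition}

We first construct points of the quadrics from bundles of rank two. Let $S$ be general, with geometric Picard group $\zz H$. Let $E$ be a globally generated bundle with $v(E)=(2,H,4)$ and $H^1(E)=H^2(E)=0$. Identify $L=H^0(E)$ and put $N=\ker(L\otimes\cO_S\to E)$. Let $\phi\colon V^\vee\to J^\vee$ be dual to the wedge product $\wedge^2L\to V$.

Put $U=H^0(\wedge^2N\otimes H)=H^0(\wedge^2N^\vee)$. We have $\chi(\wedge^2N^\vee)=18$ and $H^0(\wedge^2N)=0$, so $\dim U\geq18$. An element $\alpha\in U$ is a linear map $V^\vee\to J$ with $\alpha(x)\in\wedge^2N_x$ for $x\in S$. On $S$ we therefore have $\alpha\phi=0$ and $\alpha^\#=s'\phi$ for some $s'\in V$. By \eqref{spin},
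$$j_\alpha=(0,\phi,\alpha,s')$$
is a spinor map. The form $\omega_{j_\alpha}$ depends linearly on $\alpha$.

\begin{lemma}\label{rank}
The linear map $U\to\cK_S$, $\alpha\mapsto\omega_{j_\alpha}$, has rank at least three.
\end{lemma}

\begin{proof}
It suffices to show that $\omega_{j_\alpha}\neq0$ when $\alpha$ is not in the image of the $15$-dimensional space $J^\vee$. Viewing $\alpha$ as a skew form on $N$, the Lagrangian at $x$ is
$$\{(l,\lambda)\in L\oplus L^\vee\mid l\in N_x,\ \lambda|_{N_x}=\alpha(l,\cdot)\}.$$
This gives an extension $0\to N^\vee\to G\to E\to0$. A splitting would give a map $N\to L^\vee\otimes\cO_S$ inducing $\alpha$. Since $H^1(E^\vee)=0$, this map would extend to $L$, and $\alpha$ would come from $J^\vee$. So the extension does not split. Note also that $H^0(G)=W$.

Stability means slope stability below. Recall that a stable sheaf with Mukai vector $(\rho,\pm H,\sigma)$ has $v^2\geq-2$, that is, $\rho\sigma\leq11$.

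The bundles $E$, $N^\vee$ and $G$ are globally generated and have no non-zero maps to $\cO_S$. So their non-zero torsion-free quotients have $c_1\geq H$. In particular $E$ and $N^\vee$ are stable, and subsheaves of $G$ of rank less than six have $c_1\leq H$. A saturated subsheaf of rank at most two with $c_1=H$ would map isomorphically to $E$ and split the extension. So there is no such subsheaf.

Let $x$ be general and put $\Lambda=H^0(G\otimes\mathfrak m_x)$. By (S1), we must show that $\Lambda\otimes\cO_S\to G$ is injective.

Suppose first that $G$ has a saturated subsheaf $G_1$ of rank three with $c_1=H$. Both $G_1$ and $G_2=G/G_1$ are stable. The bound on their double duals shows that both are locally free with Mukai vector $(3,H,3)$. A non-split extension of $G_i$ by $\cO_S$ would be stable with vector $(4,H,4)$. So $H^1(G_i)=0$ and $h^0(G_i)=6$. By stability, any three linearly independent sections of $G_i$ are generically independent. Hence $\Lambda$ is an extension of the three-dimensional spaces $H^0(G_i\otimes\mathfrak m_x)$, and it generates $G$ generically.

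Suppose now that there is no such $G_1$, and that $\Lambda\otimes\cO_S\to G$ is not injective. Its kernel has even rank, and its image $F$ has more sections than its rank. So $F$ has rank four and $c_1=H$. The kernel has no sections and is therefore stable. The saturation $\bar F$ and the quotient $G/\bar F$ are stable as well. The bound for the kernel gives $\sigma(F)\geq1$, and the bound for $\bar F$ gives $\sigma(\bar F)\leq2$. Thus $\bar F/F$ has length at most one. Moreover $\sigma(G/\bar F)\geq4$, so $G/\bar F$ has colength at most one in its double dual. The fiber of $G/F$ at $x$ then has dimension at most $1+3=4$. But it has dimension six, since the sections in $\Lambda$ vanish at $x$.
\end{proof}

\begin{lemma}\label{point}
Suppose that $S$, $H$, $E$ and $p$ are defined over a field $k$, and that the skew form $\phi(p)$ is degenerate. Then the quadric $\tau^2=q_p(w)$ has a $k$-point.
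\end{lemma}

\begin{proof}
Choose a three-dimensional subspace $U_0\subset U$ that injects into $\cK_S$. Choose a basis of $L$ in which $\phi(p)$ is concentrated in the first $4\times4$ block $\bar\phi$. Let $\bar\alpha$ be the same block of $\alpha(p)$. By Proposition \ref{q},
$$q_p(\omega_{j_\alpha})=\Phi(j_\alpha(p))=\la\bar\phi,\bar\alpha\ra^2-4\Pf(\bar\phi)\Pf(\bar\alpha).$$
We need this to be a square for some non-zero $\alpha\in U_0$. This is clear if $\Pf\bar\phi=0$. Otherwise it is the discriminant of the quadratic polynomial $\lambda\mapsto\Pf(\bar\alpha+\lambda\bar\phi^*)$, where $\bar\phi^*\in\wedge^2k^4$ is the gradient of the Pfaffian at $\bar\phi$. The Pfaffian vanishes on a three-dimensional subspace of $\wedge^2k^4$. Some non-zero pair $(\alpha,\lambda)\in U_0\oplus k$ has $\bar\alpha+\lambda\bar\phi^*$ in this subspace, and $\alpha\neq0$ because $\Pf\bar\phi^*\neq0$. The polynomial then has a root in $k$, so its discriminant is a square.
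\end{proof}

\begin{proof}[Proof of Proposition \ref{section}]
Let $(S,C)$ be the generic pair, defined over $k_0=\cc(\cP)$, and put $H=\cO_S(C)$. Let $p$ be the generic point of $\pp(V^\vee)$, with residue field $k$. The field $k$ is purely transcendental over $\cc(\cY)$. So it suffices to show that the form $\tau^2-q_p$ is isotropic over $k$. By Springer's theorem, it suffices to do so over an extension of odd degree.

The curve $C$ is general, hence Brill--Noether--Petri general. So $W^1_8(C)$ is a smooth irreducible threefold, and the variety $Z=C^1_8$ of divisors of degree eight that move in a pencil is a $\pp^1$-fibration over it. For $D\in Z$ consider the Lazarsfeld--Mukai sheaf \cite{La}, given by the universal extension
$$0\to H^0(\cO_C(D))^\vee\otimes\cO_S\to E_D\to K_C(-D)\to0 .$$
It is torsion-free and generically generated. It has Mukai vector $(2,H,4)$, no higher cohomology, and a six-dimensional space of sections $L_D$. For general $D$ it is locally free and globally generated, because $|D|$ and $|K_C-D|$ have no base points.

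For every $D$, two independent sections of $E_D$ have non-zero wedge product. Otherwise they would span a subsheaf of rank one with $c_1\geq H$, and the quotient would give a non-zero map $E_D\to\cO_S$. Consequently
$$I=\{(D,[l],p')\mid D\in Z,\ [l]\in\pp(L_D),\ p'\in\pp(V^\vee)\text{ vanishes on }l\wedge L_D\}$$
is an iterated projective bundle over $Z$. By Lemma \ref{point}, the family of quadrics $\tau^2=q_{p'}(w)$ over $I$ has a rational section. The family is proper and $I$ is smooth. By the Lang--Nishimura lemma, the quadric over any field-valued point of $I$ has a point over that field. It remains to find a closed point $D\in Z_k$ of odd degree at which the skew form $\wedge^2L_D\to V\xrightarrow{p}k$ is degenerate.

Let $\cH^i$ be the bundle on $Z$ with fibers $H^i(\cO_C(D))$, of rank two for $i=0$ and four for $i=1$. The skew form takes values in $\det(\cH^0)^\vee$, and $L_D$ is an extension of $(\cH^1)^\vee$ by $(\cH^0)^\vee$. Its Pfaffian is therefore a section of a line bundle of class $c_1(\cH^1)-2c_1(\cH^0)$. The zero scheme of this section carries a zero-cycle over $k$ of degree
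$$\gamma=\big(c_1(\cH^1)-2c_1(\cH^0)\big)\cdot c_3(\cH^1).$$
We show that $\gamma$ is odd, working over an algebraic closure.

Normalize a Poincar\'e bundle at a point of $C$, and let $R^0$, $R^1$ be its direct images on $W^1_8$. Then $Z=\pp(R^0)$ and $\cH^1=R^1\otimes\cO(1)$. Here $h=c_1(\cO(1))$ is the class of divisors containing the chosen point. Put $u=-c_1(R^0)$, and let $\vartheta$ be the theta class, so that $c_1(R^1)=\vartheta-u$. The class $\vartheta^2$ is divisible by two, $h^2=uh-c_2(R^0)$, and classes of codimension four on $W^1_8$ vanish. Hence, modulo two,
$$\gamma\equiv c_1(R^1)\big(c_3(R^1)+c_1(R^1)h^2\big)\equiv u^2h^2\equiv h^4 .$$
The class of $Z$ in $\Sym^8C$ is $\vartheta^4/4!-h\vartheta^3/3!$, by \cite[Ch.~VII, \S5]{ACGH}. So on $Z$
$$h^4=\binom{11}{4}-\binom{11}{3}=165,$$
and $\gamma$ is odd.
\end{proof}

\section{The birational type of $\cM_{11,n}$ and $\cF_{11,n}$}

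\begin{proof}[Proof of Theorem \ref{M11}]
A smooth quadric with a rational point is rational. So Propositions \ref{smooth} and \ref{section} give $\cQ\sim\cY\times\pp^5$. By Theorem \ref{model} and Proposition \ref{rational}, this variety is rational.

The generic fibers of $\cY$ and $\cP$ over $\cF_{11}$ are dual Severi--Brauer varieties, and it is classical that these are birational. Indeed, a maximal torus of the automorphism group fixes a Galois-invariant coordinate simplex, and inverting the coordinates defines a birational map $\pp(V)\dashrightarrow\pp(V^\vee)$ over the ground field. Hence $\cY\sim\cP$. Finally $\cP\sim\cM_{11}$ by \cite{M3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The case $n=0$ follows from Theorem \ref{M11}. For $n\geq9$ both spaces dominate $\cF_{11,9}$, which has non-negative Kodaira dimension \cite[Thm.~0.5]{Ba}. So they are not unirational.

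Let $1\leq n\leq8$. The generic surface over $\cF_{11,n}$ has a rational point, so its polarization is given by a line bundle. This gives $\cM_{11,n}\sim\cF_{11,n}\times\pp^{11-n}$. Consider the space of $n$-pointed surfaces together with a curve in $|H|$ that has a node at the first point and passes through the others. By \cite[Thm.~0.3 and Cor.~2.7]{Ba}, it dominates $\cF_{11,n}$ and is birational to $\cM_{10,n+1}/\zz_2$, where $\zz_2$ exchanges two of the points. Its generic fiber over $\cF_{11,n}$ is open in a linear system. So it suffices to prove that $\cM_{10,n+1}/\zz_2$ is stably rational.

Since $n+1\leq9$, we may pass to the projective bundle of canonical divisors containing the marked points. By \cite[Thm.~C]{R1}, curves of genus ten with a canonical divisor correspond birationally to self-associated sets of $18$ points in $\pp^8$. By \cite[Lemma~4.2]{R2}, the moduli space of such sets is birational to $\Gamma\backslash\mathrm{SO}_{18}/\Pi$. Here $\Pi$ is the stabilizer of a Lagrangian, and $\Gamma$ is the group of signed permutations of determinant one, which permutes the points. The group $\Gamma/\pm1$ acts generically freely on $\mathrm{SO}_{18}/\Pi$. Our projective bundle is thus birational to $\Gamma'\backslash\mathrm{SO}_{18}/\Pi$, where $\Gamma'\subset\Gamma$ is the preimage of $\mathfrak S_2\times\mathfrak S_{17-n}$.

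The group $\Pi/\pm1$ is built by extensions from a unipotent group, $\mathrm{SL}_9$ and $\mathbb G_m$. It is rational, and its torsors are Zariski locally trivial. So it suffices to treat $\Gamma'\backslash\mathrm{SO}_{18}$. This variety parametrizes orthogonal decompositions of $\cc^{18}$ into $n-1$ ordered lines, an unordered pair of lines, and $17-n$ further unordered lines. As in \cite[Prop.~4.3]{R2}, pass to the vector bundle that attaches a scalar to each unordered line. Birationally, its total space parametrizes $n-1$ orthogonal lines, a plane orthogonal to them, and self-adjoint operators on this plane and on the remaining complement. This is an open subset of a tower of Grassmann bundles and vector bundles, so it is rational.
\end{proof}

\end{document}
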